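\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathsf S}
\newcommand{\sR}{\mathsf R}
\newcommand{\sr}{\mathsf r}
\newcommand{\sx}{\mathsf x}
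\newcommand{\sg}{\mathsf g}
\newcommand{\bb}{\mathsf b}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\epsilon}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Res}{\operatorname{Res}}

\title[Blowup equations with arbitrary flux]{Refined blowup equations with arbitrary flux\\ for local rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth projective rational surface, every flux and any number of Wilson loop insertions, we show that the blowup sum of the refined local Gromov--Witten theory is a linear combination of Wilson loop partition functions, with coefficients independent of the Coulomb parameter. This is a Gromov--Witten form of a conjecture of Wang. No positivity of the anticanonical class is needed. For weak del Pezzo surfaces the combination is finite, and we determine its highest term.
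\end{abstract}

\maketitle
\setcounter{section}{-1}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A blowup formula in gauge theory expresses invariants of a blown-up surface through invariants of the original surface with extra insertions~\cite{FS,NY1,NY2}. Huang, Sun and Wang~\cite{HSW} proposed an analogue for refined topological strings on local Calabi--Yau threefolds. They attach to each flux a bilinear sum of partition functions. For finitely many fluxes they predict that this sum is zero (a \emph{vanishing} equation) or a multiple of the partition function (a \emph{unity} equation). Kim, Kim and Kim~\cite{KKK} added Wilson loops to these equations. Wang~\cite[\S5.2]{Wang} conjectured that a blowup equation exists for \emph{every} flux, with a linear combination of Wilson loops on the right-hand side; see also~\cite{LWZ,GM}.

Two results on curve counting are closest to ours. Zhao~\cite{Zhao} deduced the vanishing and unity equations for stable pairs on local $\mathbb F_0$, $\mathbb F_1$ and $\mathbb F_2$ from the formulas for framed sheaves. Fu, Guo and Zhang~\cite[Theorem~II]{FGZ} treated Gromov--Witten (GW) theory. Their theorem concerns weak del Pezzo surfaces, the single vanishing flux, no insertions, and the Nekrasov--Shatashvili (NS) limit. We remove these four restrictions.

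\subsection{Refined partition functions}
Let $S$ be a smooth projective rational surface and let $E=-K_S$. This class need not be nef or effective. Put
\[
h=\ep_1\ep_2,\qquad \kappa=-\ep_1-\ep_2,\qquad \sigma=\kappa-E .
\]
Following Brini and Schuler~\cite{BS}, the refined invariants are the equivariant GW invariants of $\operatorname{Tot}(K_S)\times\C^2$, with weight $\kappa$ on the fibres of $K_S$ and weights $\ep_1,\ep_2$ on $\C^2$:
\[
\langle\alpha_1\psi^{j_1},\dots,\alpha_r\psi^{j_r}\rangle_{g,\beta}
=\int_{[\bM_{g,r}(S,\beta)]^{\rm vir}}
e\big(-R\pi_*\mathrm{ev}^*(K_S\oplus\mathcal O^{\oplus2})\big)\prod_l \mathrm{ev}_l^*(\alpha_l)\psi_l^{j_l}.
\]
We work at a point $\tau=a\sigma+\gamma$, where $a$ is the \emph{Coulomb parameter} and $\gamma\in H^2(S,\C)$. Write $m^\beta=e^{\gamma\cdot\beta}$ and $Q^\beta=m^\beta e^{-aE\cdot\beta}$. Constant maps of genus $0$ and $1$ contribute
\[
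F^{\rm cl}=\frac{P(a,\gamma)}h-\frac{\log Q^E+a\,c_2(S)(1-\kappa^2/h)}{24},\qquad
P(a,\gamma)=\frac{a^3E^2}6-\frac{a^2E\cdot\gamma}2+\frac{a\gamma^2}2 .
\]
A curve which leaves $S$ along a fibre of $K_S$ produces, under localization, the insertion $\varpi=\pt/(\kappa-\psi)$. We define the \emph{partition functions with $k$ Wilson loops} $Z_k(a,\gamma;\ep_1,\ep_2)$ by
\[
Z(\tau;y)=\sum_{k\ge0}\frac{y^k}{k!}Z_k
=\exp\Big(F^{\rm cl}+ye^a+\sum_{\beta\ne0}\sum_{g,r\ge0}(-1)^{E\cdot\beta}Q^\beta\frac{(hye^a)^r}{r!}\langle\varpi^{\otimes r}\rangle_{g,\beta}\Big).
\]
Thus $Z_0$ is the sign-twisted refined partition function. We will see that $Z_k/Z_0$ tends to $u^k$ as $\ep\to0$, where $u$ is the algebraic coordinate of the mirror, as a Wilson loop should.

For a \emph{flux} $\rho\in H^2(S,\Z)$ and $k_1,k_2\ge0$, the \emph{blowup sum} is
\begin{multline*}
\cB^\rho_{k_1,k_2}=\sum_{n\in\Z+\frac12}(-1)^{n-\frac12}\,
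Z_{k_1}(a+n\ep_1,\gamma+\ep_1\rho;\ep_1,\ep_2-\ep_1)\\
\times Z_{k_2}(a+n\ep_2,\gamma+\ep_2\rho;\ep_1-\ep_2,\ep_2).
\end{multline*}
In the language of~\cite{HSW}, its $\mathbf r$-field is $E-2\rho$.

\subsection{Main results}

\begin{maintheorem}\label{thm:I}
Let $S$ be any smooth projective rational surface. For every $\rho\in H^2(S,\Z)$ and all $k_1,k_2\ge0$, there are unique series $C_k(\gamma;\ep_1,\ep_2)$, independent of $a$, such that
\[
\cB^\rho_{k_1,k_2}=\sum_{k\ge0}C_k\,Z_k(a,\gamma;\ep_1,\ep_2).
\]
\end{maintheorem}

The identity holds in the Novikov completion described in \S\ref{ss:nov}. Its content is that no negative $k$ is needed. Write $\chi(L)=1+\frac12L\cdot(L+E)$ for the holomorphic Euler characteristic.

\begin{maintheorem}\label{thm:II}
\textup{(i)} Suppose $E^2>0$, and put
\[
k_{\max}=k_1+k_2-\min_{N\in\Z}\chi(\rho+NK_S).
\]
Then $C_k=0$ for $k>k_{\max}$. If $k_1=k_2=0$ and $\rho\in\Z E$, then $k_{\max}=-1$. In all other cases $k_{\max}\ge0$ and $C_{k_{\max}}\neq0$. Each $C_k$ is $m^{E/12-\rho/2}$ times a Laurent polynomial in $m$, and is determined by the invariants with $E\cdot\beta\le k_{\max}-k$.

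\textup{(ii)} The equation $\cB^0_{0,0}=0$ holds if and only if $E^2\ge0$.
\end{maintheorem}

The equations of~\cite{HSW} are the cases $k_1=k_2=0$, $k_{\max}\le0$. The equation of~\cite{FGZ} is the limit $\ep_1\to0$ of the case $k_{\max}=-1$; see \S\ref{ss:ex}.

\begin{remark}
All our statements concern GW theory. We do not compare $Z_k$ with the sheaf-theoretic or gauge-theoretic Wilson loops. Nor do we treat irrational surfaces, or threefolds with several compact divisors, which Wang's conjecture also covers.
\end{remark}

\subsection{Outline of the paper}
In \S\ref{sec:red} we reduce Theorem~\ref{thm:I} to the assertion that a certain Laurent series in $u$ has no negative powers. In \S\ref{sec:graph} we express $Z(\tau;y)$ as a graph sum whose singularities lie at the eigenvalues of quantum multiplication by $E$. In \S\ref{sec:con} we determine these singularities. In \S\ref{sec:proof} we show that they cancel in the blowup sum, so that the Laurent series defines an entire function. Theorem~\ref{thm:II} and examples are in \S\ref{sec:ex}.

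Several ideas come from earlier work. The cancellation of modular anomalies in blowup sums was studied in~\cite{HSW,Sun}, and the Poisson summation we use is of the kind found in~\cite{EM}. Refined anomaly equations for local $\mathbb P^2$ were proved in~\cite{BS}. The passage from local regularity to polynomiality follows Givental's approach to Hirota equations~\cite{Giv3}. Proposition~\ref{prop:gap} is a conifold gap statement; unrefined ones were proved in~\cite{Bri,CGYZ,CCFZ}. In particular, the use of the $x$--$y$ swap to obtain a vanishing rule, as in Lemma~\ref{lem:vertex}(a), appears in Chen--Chen--Fang--Zong~\cite[Lemma~2.2]{CCFZ} for other spectral curves.

\section{Reduction to a statement about Laurent series}\label{sec:red}

\subsection{The blowup sum as a Novikov series}\label{ss:nov}
Novikov series are completed with respect to an ample class having positive intersection with $E$. Their coefficients are formal sums of homogeneous rational functions of $\ep_1,\ep_2$ of degrees $0,1,2,\dots$. The invariant $\langle\varpi^{\otimes r}\rangle_{g,\beta}$ has degree $2g-2$, and vanishes unless $E\cdot\beta\ge1-g$. We write $\log Z_0=F_0/h+F_1+F_2+\cdots$, where $F_0$ is independent of $\ep$.

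An index $p=1,2$ refers to the weights in the $p$-th factor of the blowup sum. Then $h_p=h-\ep_p^2$, $\kappa_p=\kappa+\ep_p$, and
\begin{equation}\label{eq:sums}
\frac{\ep_1^j}{h_1}+\frac{\ep_2^j}{h_2}=\frac1h,\ 0,\ -1,\ \kappa\qquad\text{for } j=0,1,2,3.
\end{equation}
Put $\Lambda=\cB^\rho_{k_1,k_2}/Z_0$. By \eqref{eq:sums} and Noether's formula,
\begin{equation}\label{eq:Lambda}
\Lambda=m^{E/12-\rho/2}\sum_n(-1)^{n-\frac12}\,m^{\beta_n}e^{(k_1+k_2-\chi(L_n))a+\vartheta_n}\,(1+\cdots).
\end{equation}
The dots stand for a Novikov series in the $Q^\beta$ with $\beta\ne0$ effective, and
\begin{gather*}
L_n=\rho-(n+\tfrac12)E,\qquad \beta_n=\tfrac12(n^2-\tfrac14)E-(n-\tfrac12)\rho,\\
\vartheta_n=n(k_1\ep_1+k_2\ep_2)+\kappa\big(P(n,\rho)+\tfrac1{24}(\rho-nE)\cdot E\big).
\end{gather*}
The class $\beta_n$ is integral and $\chi(L_n)-E\cdot\beta_n$ does not depend on $n$. Hence $\Lambda$ is a monomial times a Novikov series.

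Let $u=e^a(1+\cdots)$ be the part of degree zero of $Z_1/Z_0$. We use $(u,m)$ as variables. We have $Z(\tau;y)/Z_0=e^{yu}\sum_j\cD_jy^j$, with finitely many $j$ in each degree. Therefore
\[
Z_k/Z_0=\cD u^k,\qquad \cD=\sum_j\cD_j\partial_u^j=1+(\text{terms of positive degree}).
\]
Since $\cD$ is invertible, Theorem~\ref{thm:I} is equivalent to the following statement:
\begin{equation}\label{eq:goal}
C:=\cD^{-1}\Lambda\ \text{ contains no negative power of }u .
\end{equation}

\subsection{Specialization of the parameters}\label{ss:spec}
By deformation invariance, we may assume that $S$ is the blowup of $S_0$ at $b\ge0$ general points, where either $S_0=\mathbb P^2$, or $S_0=\mathbb P^1\times\mathbb P^1$ and $b=0$. Let $e_1,\dots,e_b$ be the exceptional classes. For a class $\beta$, put $\ell=-K_{S_0}\cdot\beta$ and $\ell'=\sum_je_j\cdot\beta$, so that $E\cdot\beta=\ell-\ell'$.

We make the following specialization, where $\delta$ is a formal variable.
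\begin{itemize}
\item $m^{e_j}=1/(c_j\delta)$, with distinct $c_j\in\C^*$.
\item On $\mathbb P^2$, $m=1$ on the class of a line. On $\mathbb P^1\times\mathbb P^1$, $m=1$ on one ruling and $m$ is a negative real number on the other.
\item The ratio $\ep_1/\ep_2$ is a positive irrational number.
\end{itemize}
Only finitely many classes with given $(\ell,\ell')$ occur in $C$, and their specialized monomials are linearly independent functions of these choices. It therefore suffices to prove \eqref{eq:goal} after every such specialization. Derivatives in $\gamma$ are always taken before specializing. The derivative along $\sum e_j$ becomes $\delta\partial_\delta$.

Let $\K=\C(\!(\delta)\!)$ and $H=H^*(S,\C)$, with Poincar\'e pairing $(\,,)$. Let $\cE=E*$ be small quantum multiplication on $S$, with Novikov variables $m^\beta$. We use three facts about genus-zero primary invariants from~\cite{GP}. The invariant of $e_j$ is $1$. Every other class with a nonzero invariant has $\ell>0$ and all $e_j\cdot\beta\ge0$. Classes pulled back from $S_0$ have the same invariants as on $S_0$. Thus
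\[
\cE=\sum_j(c_j\delta)^{-1}e_j\,(e_j,\cdot)+\cE',
\]
where $\cE'$ is regular at $\delta=0$ and its $H^*(S_0)$-block reduces to the corresponding operator of $S_0$. By Hensel's lemma (compare~\cite{Bay}), $\cE$ has distinct eigenvalues $u_i\in\K$ and orthonormal eigenvectors $\sr_i\in H[[\delta]]$. They are of two kinds.
\begin{itemize}
\item \emph{Inner} eigenvalues $u_i=u_i^0+O(\delta)$. Together with their eigenvectors, they reduce to those of $S_0$. The $u_i^0$ lie on one circle centred at $0$.
\item \emph{Exceptional} eigenvalues $u_{e_j}=-1/(c_j\delta)+O(1)$, with $\sr_{e_j}=\ii e_j+O(\delta)$.
\end{itemize}
In particular the quantum product is semisimple. We put
\[
\Delta_i=u-u_i,\qquad G=(u-\cE)^{-1}=\sum_i\Delta_i^{-1}\sr_i\,(\sr_i,\cdot).
\]
Since $(1,\sr_i)\ne0$, the function $(1,G1)$ is not zero.

Put $\xi=u\delta$, so that $m^\beta u^{-E\cdot\beta}$ is a constant multiple of $u^{-\ell}\xi^{\ell'}$. Define
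\[
\cR_0=\C[\xi][[u^{-1}]],\qquad \cR=\cR_0[u,\xi^{-1}]\supset\K,\qquad
w_j=c_j\delta\Delta_{e_j},\qquad w=\prod_jw_j .
\]
Note that $w_j\equiv1+c_j\xi$ modulo $u^{-1}\cR_0$. An element of $\cR[w^{-1}]$ can be expanded in three ways.
\begin{itemize}
\item Its \emph{Novikov expansion} is taken in powers of $\xi^{-1}$. All GW series are understood in this way.
\item Its \emph{flopped expansion} is taken in powers of $\xi$, and lies in $\C(\!(u^{-1})\!)(\!(\delta)\!)$.
\item Its Laurent expansion at $u_{e_j}$ lies in $\K(\!(\Delta_{e_j})\!)$.
\end{itemize}
On $\cR$ the first two agree term by term. By Weierstrass division, an element of $\cR_0$ vanishing at $u_{e_j}$ is divisible by $w_j$. Hence an element of $\cR_0[w^{-1}]$ with no pole at any $u_{e_j}$ lies in $\cR_0$, and likewise for $\cR$.

\section{A graph sum for the refined partition functions}\label{sec:graph}

\subsection{Periods}
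Let $\mu$ act on $H^{2j}$ by $j-1$, and let $H'=H^0\oplus H^2=1^\perp$. We identify scalars with multiples of $1\in H$. For $x=x_0+x_2\in H'$, put $\partial_x=-x_0\partial_u+\partial_{x_2}$, where $\partial_{x_2}$ differentiates in $\gamma$ at fixed $u$. Put $p_s=\pt+s$.

Let $\sS(z)=\sum_k\sS_kz^{-k}$ be the fundamental solution of $S$, given by
\[
(\sS\alpha,\alpha')=(\alpha,\alpha')+\sum_{\beta\ne0}m^\beta\Big\langle\frac{\alpha}{z-\psi},\alpha'\Big\rangle^S_{0,\beta}.
\]
Let $Y_i=e^{u_i/z}\sum_k\sr_{i,k}z^k$, with $\sr_{i,0}=\sr_i$, be the formal solutions of
\[
(z\partial_z+z^{-1}\cE+\mu)Y=0,\qquad z\partial_{x_2}Y=x_2*Y .
\]
With $(\nu+1)_k=(\nu+1)\cdots(\nu+k)$, define
\begin{gather*}
f_i(\nu)=\sum_{k\ge0}\sr_{i,k}\frac{(-\Delta_i)^k}{(\nu+1)_k},\qquad
q_i(\nu)=\sum_{k\ge0}(1,\sr_{i,k})\frac{(-\Delta_i)^{k+1}}{(\nu+1)_{k+1}},\\
f_i=f_i(0),\qquad a_i=q_i(0),\qquad f_\infty=-\sum_{k\ge0}k!\,u^{-k-1}\sS_k\pt .
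\end{gather*}
Comparison of coefficients gives
\begin{align}
\partial_u\big(\Delta_i^\nu f_i(\nu)\big)&=G(\nu-\mu)\Delta_i^\nu f_i(\nu),\label{eq:odenu}\\
\partial_xf&=x*G\mu f\qquad(f=f_i,f_\infty;\ x\in H').\label{eq:ode}
\end{align}
Moreover $\partial_xa_i=(x,f_i)$, since the two sides have the same $u$-derivative and agree at $u=u_i$. We will see in Proposition~\ref{prop:graph} that
\begin{equation}\label{eq:mirror}
a=\log u+a_+,\qquad a_+=-\sum_{d=E\cdot\beta\ge2}(d-1)!\,\langle\pt\,\psi^{d-2}\rangle^S_{0,\beta}\,m^\beta u^{-d}.
\end{equation}
Until then we take \eqref{eq:mirror} as the definition of $u$. The string and divisor equations give $\partial_xa=(x,f_\infty)$. We write
\[
\omega=\partial_ua=-(1,f_\infty),\qquad \Phi x=\partial_x\tau=x_2+(x,f_\infty)\sigma .
\]
The symbol $\nabla_x\nabla_{x'}\cdots$ denotes the derivative in the linear coordinates $(a,\gamma)$, evaluated on the vectors $\Phi x,\Phi x',\dots$.

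The class $x_2=-K_{S_0}$ is orthogonal to the $e_j$, and curves with $\ell=0$ miss a general point. So the recursion $\partial_{x_2}\sS_{k+1}\pt=x_2*\sS_k\pt$ shows that every nonzero class occurring in $\sS\,\pt$ has $\ell>0$ and $\ell'\ge0$. Consequently
\begin{equation}\label{eq:inR}
f_\infty\in u^{-1}H\otimes\cR_0,\qquad a_+\in u^{-1}\cR_0,\qquad u\omega\in1+u^{-1}\cR_0 .
\end{equation}

Define $s_i$ and $s_\infty$ by $(p_{s_i},f_i)=0$ and $(p_{s_\infty},f_\infty)=0$. For all $f$ and $s$,
\begin{equation}\label{eq:mu}
-\mu f=(p_s,f)\,1-(1,f)\,p_s .
\end{equation}
Together with \eqref{eq:ode}, this gives
\begin{equation}\label{eq:logder}
\partial_u\log(1,f_i)=-(G1,p_{s_i}),\qquad \partial_u\log\omega=-(G1,p_{s_\infty}).
\end{equation}

\subsection{The graph sum}
From now on $\nu=\kappa/z$, and $z$ stands for $-\psi$. Let
\[
\Xi=c_{1/\ep_1}(\mathbb E^\vee)\,c_{1/\ep_2}(\mathbb E^\vee)\,c_{1/\kappa}(\mathbb E^\vee),
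\]
a product of Chern polynomials of the dual Hodge bundle. For a series $q=cz+O(z^2)$ with $c\neq0$, and for $2g-2+r>0$, put
\[
[\alpha_1,\dots,\alpha_r]^q_g=(h\kappa)^{g-1}\sum_{l\ge0}\frac{c^{2-2g-r-l}}{l!}\int_{\bM_{g,r+l}}\Xi\,\prod_{j\le r}\alpha_j(-\psi_j)\prod_{j>r}\big(q(-\psi_j)+c\psi_j\big).
\]
This finite sum is homogeneous of degree $2-2g-r$ in $q$. By the dilaton equation, differentiation in $q$ adds an insertion. For a parameter $s$, put
\[
\sR^s_i(z)=f_i(\nu)+\nu^{-1}(p_s,f_i(\nu))\,1 .
\]

\begin{definition}
For $x\in H$, let $\cG_s(x)$ be the sum over connected stable graphs, with vertices labelled by eigenvalues, of the following contributions, each divided by the order of the automorphism group. A vertex of genus $g$ and label $i$ carries $[\cdots]_g^{q_i(\nu)}$. A leg at this vertex carries $(x,f_i(\nu))$. An edge between labels $i$ and $j$ carries
\[
h\kappa\,\frac{(\sR_i^s(z_1),\sR_j^s(z_2))-\delta_{ij}}{z_1+z_2}.
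\]
For $x\in H'$, define
\[
\cW_s(x;y)=\sum_k\frac{y^k}{k!}\cW_{s,k}(x)=\exp\Big(y(u-x_0)+\tfrac12hsy^2+\cG_s(x-hyp_s)\Big).
\]
\end{definition}

The edge term depends on $s$ only through the summand $hs\,(1,f_i(\nu_1))(1,f_j(\nu_2))$. The proof below shows that it is a power series for $s=s_\infty$, so it is one for every $s$. Wick's theorem gives
\begin{equation}\label{eq:heat}
\cW_s=\exp\big(\tfrac12hs\,\partial_{x_0}^2\big)\cW_0 .
\end{equation}
Here and below $\partial_{x_0}$ is the derivative in the variable $x_0$. Give $x$ degree $1$ and $y$ degree $0$. Then $e^{-yu}\cW_s$ is $1$ plus terms of positive degree. In each degree it is a polynomial in $x,y,s$, whose coefficients are rational functions of $u$ over $\K$ with poles only at the $u_i$ and at infinity.

\begin{proposition}\label{prop:graph}
The two definitions of $u$ agree. Up to an invertible factor depending only on $\ep$,
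\[
Z(\tau+\Phi x;y)=\exp\Big(\frac{F_0+\nabla_xF_0+\frac12\nabla_x^2F_0}h+F_1\Big)\,\cW_{s_\infty}(x;y).
\]
In particular,
\begin{equation}\label{eq:yuk}
\nabla_x\nabla_{x'}\nabla_{x''}F_0=-(x*x',Gx'').
\end{equation}
\end{proposition}

The omitted factor comes from constant maps of genus at least two.

\begin{proof}
\emph{Step 1: the twisted formal solution.}
Give $S$ the Novikov variables $m^\beta\lambda^{E\cdot\beta}$, and twist its theory by the inverse Chern polynomial $c_{1/\kappa}^{-1}$ of $K_S$. We work with formal series in $1/\kappa$ and mark twisted objects by a prime. The twisted pairing is $(\alpha,\alpha')'=\int_S\alpha\alpha'/(1-E/\kappa)$. The refined theory is obtained by twisting also by the two trivial line bundles, multiplying genus $g$ by $(h\kappa)^{g-1}$, and setting $\lambda=-\kappa/u$.

Let $\Gamma(v)=\exp\big((e^{z\partial_v}-1)^{-1}\log(1-v/\kappa)\big)$, where the primitive vanishes at $v=0$. Then $\Gamma(v+z)=(1-v/\kappa)\Gamma(v)$. Denote adjoints by a star, and put
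\[
I=\Gamma(E)^{-1}\Gamma(E+z\lambda\partial_\lambda)\sS^*
=\sum_\beta m^\beta\lambda^{E\cdot\beta}\prod_{j=0}^{E\cdot\beta-1}\Big(1-\frac{E+jz}\kappa\Big)\sS_\beta^* .
\]
We use the following results, with the sign of $z$ chosen so that $z\sS^*1$ lies on Givental's cone.
\begin{enumerate}
\item[(a)] At a semisimple point $\mathbf t$, the ancestor potential is the quantization of $(Y^*_{\mathbf t})^{-1}$ applied to a product of Kontsevich--Witten tau functions. This is a sum over stable graphs. The quantization of $\sS_{\mathbf t}^*$ converts ancestors to descendants~\cite{Giv2,Tel}.
\item[(b)] Twisting by a line bundle with first Chern class $-v$ acts on the descendant potential, up to a scalar, by the quantization of $\Gamma(v)^{-1}$~\cite{CG}.
\item[(c)] The columns of $I$ form a basis of the tangent space to the twisted cone at $zI1$~\cite{CG,CCIT}.
\end{enumerate}
We have $I1=1+a_+\sigma/z+O(z^{-2})$ and $Ix_2=(x_2+z\partial_{x_2})I1$. So (c) gives $I=\sS'^*\Pi$, where $\sS'$ is the twisted fundamental solution at $a_+\sigma$, the matrix $\Pi$ has no negative powers of $z$, and
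\[
\Pi1=1,\qquad \Pi x_2=\Phi x_2 .
\]
By (b), there is a point $\mathbf t=O(1/\kappa)$ with $\Gamma(E)^{-1}\sS^*_{\mathbf t}=\sS'^*M$, where $M$ is a power series in $z$. By (a), the twisted ancestor potential is then the graph sum for the formal solution $Y'$ defined by $Y'^*M=Y^*_{\mathbf t}$. Its terms of genus $g\ge2$ without insertions are fixed by the dilaton equation.

Write $\Gamma(E+z\lambda\partial_\lambda)\sS^*=\sS^*N$ and $\sS^*_{\mathbf t}=\sS^*N_1$. The matrices $N$ and $N_1$ are computed from the quantum differential equation alone. Hence also $\Gamma(z\lambda\partial_\lambda)Y^*=Y^*N$ and $Y^*_{\mathbf t}=Y^*N_1$. Since $\Pi=MN_1^{-1}N$, we obtain
\[
Y'^*\Pi=\Gamma(z\lambda\partial_\lambda)Y^* .
\]
For $\alpha\in H^{2j}$, homogeneity gives $(\alpha,Y_i)=e^{u_i\lambda/z}\sum_k(\alpha,\sr_{i,k})z^k\lambda^{j-1-k}$. For $l\in\Z$, the functional equation of $\Gamma$ gives
\[
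\Gamma(lz)\lambda^l=\Gamma(0)\,u^{-\nu}(-z\partial_u)^lu^\nu,
\]
with the convention $\partial_u^{-1}u^\nu=u^{\nu+1}/(\nu+1)$. The factor $e^{u_i\lambda/z}$ thus acts as the shift $u\mapsto u-u_i$. Writing $u^\nu Y_i'=\Gamma(0)\Delta_i^\nu\sR_i'$, we get
\begin{equation}\label{eq:twR}
(\Pi\alpha,\Delta_i^\nu\sR'_i)'=(-z\partial_u)^{j-1}\big(\alpha,\Delta_i^\nu f_i(\nu)\big).
\end{equation}
So $\sR'_i$ is a power series in $z$, and the $\Gamma(0)\sR_i'$ are the columns of the twisted $R$-matrix. By (b) for a point, the scalar $\Gamma(0)$ and the two remaining twists insert $\Xi$ at each vertex. For $\alpha=1$, formula \eqref{eq:twR} shows that the dilaton-shifted argument $z(1,\sR_i')'$ of the vertex is $q_i(\nu)$.

\emph{Step 2: legs and edges.}
The vector $Y=\Delta_i^\nu\sR'_i$ satisfies the twisted quantum differential equation
\begin{equation}\label{eq:twqde}
z\partial_uY=\omega\,\sigma*'Y .
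\end{equation}
Hence $(\Phi1,Y)'=-z\partial_u(1,Y)'$, and \eqref{eq:twR} gives
\[
(\Phi x,\sR_i')'=(x,f_i(\nu))=(x,\sR_i^s)\qquad(x\in H').
\]
This identifies the legs. Define $\Psi$ by $\Psi\sR_i'=\sR_i^{s_\infty}$, so that $(x,\Psi\,\cdot)=(\Phi x,\cdot)'$ for $x\in H'$. By \eqref{eq:odenu}, \eqref{eq:mu} and \eqref{eq:logder},
\begin{equation}\label{eq:test}
\omega\,\partial_u\big(\omega^{-1}(1,\Psi Y)\big)=\nu\,(G1,\Psi Y).
\end{equation}
By \eqref{eq:twqde}, the left side is $-z^{-1}\omega^2(\sigma*'\sigma,Y)'$. Thus $(G1,\Psi\,\cdot)$ is also independent of $z$, and \eqref{eq:test} holds for every solution of \eqref{eq:twqde}. As $G1\notin H'$, the map $\Psi$ is independent of $z$. At $z=0$ it matches orthonormal bases, so it is an isometry. This identifies the edges.

\emph{Step 3: Wilson loops.}
The insertion $e^a\varpi$ corresponds to the ancestor insertion $Y^W/(\kappa-\bar\psi)$, where $Y^W=u\,\sS'(\kappa)\pt$ solves \eqref{eq:twqde} at $z=\kappa$. In $(I\alpha,\pt)'$, the terms with $E\cdot\beta\ge2$ contain the factor $1-z/\kappa$. Those with $E\cdot\beta=1$ vanish, since $\langle\pt,1\rangle^S_{0,\beta}=0$ is the only invariant allowed by dimension. So $(\Pi\alpha,Y^W)'=u(\alpha,\pt)$, which gives
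\[
(1,Y^W)'=u,\qquad(\Phi x_2,Y^W)'=0,\qquad(\Phi1,Y^W)'=-\kappa .
\]
The first equality says that the part of degree zero of $Z_1/Z_0$ is $u$. The other two give $\Psi Y^W=-\kappa p_s$ for some $s$, and \eqref{eq:test} at $\nu=1$ gives $s=s_\infty$. The corresponding leg is
\[
\frac{-\kappa\,(p_s,\sR_i^s(z))}{\kappa+z}=-(p_s,f_i(\nu)).
\]
The unstable genus-zero terms involving $y$ are $yu$, its first derivative $-yx_0$, and the two-point term
\[
\frac{(hy)^2}{2h\kappa}\cdot\frac{(Y^W,Y^W)'}{2\kappa}=\frac12hsy^2 .
\]
This proves the formula. Equation \eqref{eq:yuk} is the contribution of the trivalent vertices of genus zero.
\end{proof}

\section{The singularities of the graph sum}\label{sec:con}

\subsection{A Hodge integral identity}
Put $\phi_j=(1+jz/\kappa)^{-1}=\nu/(\nu+j)$ for $j\ge0$. For $J=(j_1,\dots,j_r)$, write $|J|=\sum j_l$ and $[J]_g=[\phi_{j_1},\dots,\phi_{j_r}]_g^{1-\phi_1}$. Define the Barnes series
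\[
\sum_{g\ge0}B_g(t)=-\frac1{4\sinh(\ep_1\partial_t/2)\sinh(\ep_2\partial_t/2)}\log t,\qquad
\bb(t;v)=\sum_{2g-2+r>0}\frac{v^r}{r!}B_g^{(r)}(t),
\]
where $B_g$ has degree $2g-2$ in $\ep$. In particular $B_1=b_1\log t$, with $b_1=(\ep_1^2+\ep_2^2)/24h$.

\begin{lemma}\label{lem:vertex}
Let $2g-2+r>0$.
\begin{enumerate}
\item[(a)] If $0<|J|<2g-2+r$, then $[J]_g=0$.
\item[(b)] If $J=(0,\dots,0)$, then $a^{2-2g-r}[J]_g=\partial_a^r\big(B_g(-\ii a)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The string and dilaton equations read $[1,J]_g=|J|\,[J]_g$ and $[0,J]_g-[1,J]_g=(2-2g-r)[J]_g$. Hence
\[
[0,J]_g=(|J|+2-2g-r)[J]_g .
\]
By induction on $r$, it suffices to prove (a) when all $j_l\ge1$. It suffices to prove (b) for $r=1$ and for $(g,r)=(0,3)$, and in the latter case both sides are $1/(ha)$.

We may take $\ep_1,\ep_2,t>0$. Let $\omega_{g,r}$ be the differentials of topological recursion on the rational curve
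\[
\sx=\ep_1\log\zeta+\ep_2\log(t-\zeta),\qquad \mathsf y=\zeta .
\]
There is one critical point $\zeta_c=-t\ep_1/\kappa$, and $\sx''(\zeta_c)=\kappa^3/(ht^2)$. By~\cite{Eyn,DOSS}, the $\omega_{g,r}$ are the integrals of a rank one Givental class. Its inverse $R$-matrix and its dilaton-shifted argument are the normalized saddle point expansions of
\[
\int e^{\sx/\psi}\,d(\zeta-\zeta_c)^{-1}\qquad\text{and}\qquad \int e^{\sx/\psi}\,d\mathsf y .
\]
After integration by parts, the first is the Beta integral with arguments $\ep_1/\psi,\ep_2/\psi$, whose Stirling series is the inverse $R$-matrix of $\Xi$. The second has both arguments raised by one, which gives the extra factor $(1-\psi/\kappa)^{-1}$. Therefore
\begin{equation}\label{eq:dict}
h^{2g-2}\omega_{g,r}=A^r(\ii t)^{2-2g}\sum_{k_1,\dots,k_r\ge0}[(-z)^{k_1},\dots,(-z)^{k_r}]_g^{1-\phi_1}\prod_ld\,\partial_{\sx}^{k_l}\frac1{\zeta_l-\zeta_c},
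\end{equation}
with $A\ne0$ independent of $g$ and $r$.

Put $\mathcal S(v)=2v^{-1}\sinh(v/2)$, $T_p=\mathcal S(\hbar\partial/\ep_p)^{-1}$, and
\[
\hat\sx=\hat\sx_1+\hat\sx_2,\qquad \hat\sx_1=\ep_1T_1\log\zeta,\qquad \hat\sx_2=\ep_2T_2\log(t-\zeta).
\]
Since $\mathsf y$ is an affine coordinate, \cite[Proposition~3.1]{ABDKS} gives
\begin{multline}\label{eq:swap}
\omega_{g,r}=-[\hbar^{2g-2+r}]\prod_{l=1}^r\Big(\sum_{k\ge0}\Big(d_l\frac1{d\sx(\zeta_l)}\Big)^k[v_l^k]\,e^{-v_l(\mathcal S(v_l\hbar\partial)\hat\sx-\sx)(\zeta_l)}\Big)\\
\sum_{r\text{-cycles }\pi}\ \prod_{l=1}^r\frac{d\zeta_l}{\zeta_l-\zeta_{\pi(l)}+\hbar(v_l+v_{\pi(l)})/2}.
\end{multline}
The only denominators on the right are $\zeta_l$, $\zeta_l-t$, $\zeta_l-\zeta_c$ and $\zeta_l-\zeta_{l'}$. So $\omega_{g,r}$ is regular at $t=0$. It is homogeneous of degree $2-2g-r$ in $(t,\zeta)$. Hence it is $O(\varepsilon^{2g-2+r})$ under the scaling $\zeta\mapsto\zeta/\varepsilon$.

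In the coordinate $X=e^{\sx/\kappa}$ at infinity, Lagrange inversion shows that the coefficient of $X^j$ in $(\zeta-\zeta_c)^{-1}$ is a nonzero multiple of $\binom{-j\ep_2/\kappa-1}{j-1}$. This is nonzero because $\ep_1/\ep_2$ is irrational. Also $\partial_\sx X^j=(j/\kappa)X^j$. By \eqref{eq:dict}, the coefficient of $\prod_ld(X_l^{j_l})$ in $\omega_{g,r}$ is therefore a nonzero multiple of $[J]_g$. This proves (a).

For (b), integrate $\omega_{g,1}$ from $0$ to $t$. The vector field $\partial_\sx$ vanishes at both ends, so only the term $[0]_g$ of \eqref{eq:dict} contributes. To integrate \eqref{eq:swap}, insert $e^{\varepsilon\sx}$ and continue analytically from large $\varepsilon$ to $\varepsilon=0$. Integration by parts turns $d\frac1{d\sx}$ into $-\varepsilon$, and each integral has at most a simple pole at $\varepsilon=0$. Write $\theta=\hat\sx-\sx=\theta_1+\theta_2$, where $\theta_1$ is even in $\zeta$ and $\theta_2$ is even in $t-\zeta$. With $\mathrm{f.p.}$ denoting Hadamard's finite part,
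\begin{align*}
\sum_{g\ge1}\hbar^{2g}\int_0^t\omega_{g,1}
&=\int_0^te^{\varepsilon\sx}\big(\theta+\tfrac\varepsilon2\theta^2\big)d\zeta\,\Big|_{\varepsilon=0}\\
&=\mathrm{f.p.}\!\int_0^t\theta\,d\zeta+\ep_1^{-1}\Res_{\zeta=0}\theta_1\hat\sx_2\,d\zeta-\ep_2^{-1}\Res_{\zeta=t}\theta_2\hat\sx_1\,d\zeta\\
&=\big((T_1-1)(\ep_1+\ep_2T_2)+(T_2-1)(\ep_2+\ep_1T_1)\big)\partial_t^{-1}\log t\\
&=-\kappa\,(T_1T_2-1)\,\partial_t^{-1}\log t .
\end{align*}
At $\hbar=h$ this is $h\kappa\sum_{g\ge1}B_g'(t)$. So (b) holds for $r=1$ up to a factor independent of $g$. This factor is $1$, because
\[
[0]_1=-\frac\kappa{24}\Big(\frac1{\ep_1}+\frac1{\ep_2}+\frac2\kappa\Big)=b_1.\qedhere
\]
\end{proof}

\subsection{Factorization at an eigenvalue}
For each eigenvalue put
\[
t_i=-\ii a_i,\qquad \bb_i(x)=\bb\big(t_i;-\ii(x,f_i)\big).
\]

\begin{proposition}\label{prop:gap}
The coefficients of $e^{-\bb_i(x)}\cW_{s_i}(x;y)$ lie in $\K[[\Delta_i]]$.
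\end{proposition}

\begin{proof}
Write $\Delta=\Delta_i$. Call a series \emph{small} if it has the form $\sum_{j\ge1}\Delta^jv_j\phi_j$ with all $v_j$ regular at $\Delta=0$. By partial fractions, $1/(\nu+1)_k-1/k!$ is a linear combination of $\phi_1,\dots,\phi_k$. So $f_i(\nu)-f_i$ and $q_i(\nu)-a_i$ are small. By the definition of $s_i$, the Wilson leg $(p_{s_i},f_i(\nu))$ is small. Since $\nu^{-1}\phi_j=(1-\phi_j)/j$, we get
\[
\sR_i^{s_i}(z)=\sum_{j\ge0}\Delta^jv_j\phi_j(z),\qquad v_j\in H\otimes\K[[\Delta]].
\]

We claim that every half-edge at a vertex labelled $i$ is small. For an edge to another label, subtract from the numerator its value at $z_1=-z_2$, which is zero, and use
\[
\frac{\phi_j(z_1)-\phi_j(-z_2)}{z_1+z_2}=-\frac j\kappa\,\phi_j(z_1)\phi_j(-z_2).
\]
For an edge with both ends labelled $i$, use
\[
\phi_j(z_1)\phi_k(z_2)=\frac{j\phi_j(z_1)+k\phi_k(z_2)}{j+k}-\frac{jk\,(z_1+z_2)}{\kappa(j+k)}\,\phi_j(z_1)\phi_k(z_2)\qquad(j+k>0).
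\]
The numerator becomes $c+\varphi(z_1)+\varphi(z_2)$, with $\varphi$ small and $c$ independent of $z$, plus $z_1+z_2$ times a series which is small in both variables. It vanishes at $z_2=-z_1$. The functions $1,\phi_j(z),\phi_j(-z)$, $j\geq1$, are linearly independent, so $c=\varphi=0$. This proves the claim.

Since $q_i(\nu)$ vanishes at $z=0$, we can write
\[
q_i(\nu)=a_i(1-\phi_1)+\sum_{j\ge2}\Delta^jv_j'(\phi_j-\phi_1),\qquad v_j'\in\K[[\Delta]].
\]
Here $a_i$ is $\Delta$ times a unit. Expand each vertex labelled $i$ in a Taylor series about $a_i(1-\phi_1)$. The perturbation is small and is $O(\Delta^2)$, so the expansion converges $\Delta$-adically. A term with insertions $\phi_{j_1},\dots,\phi_{j_r}$ is a regular multiple of
\[
\Delta^{|J|}\,a_i^{2-2g-r}\,[J]_g .
\]
By Lemma~\ref{lem:vertex}(a), it is regular unless $|J|=0$. Vertices with other labels are regular at $\Delta=0$. So the only singular terms of $\cG_{s_i}(x-hyp_{s_i})$ come from a single vertex labelled $i$, without edges, Wilson legs or perturbations, whose legs all carry $(x,f_i)\phi_0$. By Lemma~\ref{lem:vertex}(b), their sum is $\bb_i(x)$.
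\end{proof}

\begin{corollary}\label{cor:F1}
Put $\mathbf\Delta=w\prod_{i\ \rm inner}\Delta_i$. Up to a term independent of $u$,
\[
F_1=-\tfrac12\log\omega+b_1\log\mathbf\Delta .
\]
\end{corollary}

\begin{proof}
Let $c(s)$ be the coefficient of $x_0$ in the genus-one part of $\cG_s$. By \eqref{eq:heat} and \eqref{eq:yuk}, $c(s)=c(0)-\frac s2(1,G1)$. Thus $c(s)+\frac12(G1,p_s)$ is a rational function of $u$, independent of $s$. Taking $s=s_\infty$ and using \eqref{eq:logder}, we see that it equals $-\partial_u(F_1+\frac12\log\omega)$, which is $O(1/u)$. Taking $s=s_i$, we see that its polar part at $u_i$ is $-b_1/\Delta_i$. It has no other poles.
\end{proof}

\begin{corollary}\label{cor:local}
Let $x'\in H'\otimes\K[[\Delta_i]]$ satisfy $-\ii(x',f_i)=R\in\Z+\frac12$. Then
\[
\Delta_i^{R^2/2-1/8}\,e^{-\bb_i(x)}\prod_{p=1,2}\cW^{(p)}_{s_i,k_p}(x+\ep_px')
\]
has coefficients in $\K[[\Delta_i]]$.
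\end{corollary}

\begin{proof}
By the symmetry $\ep\mapsto-\ep$, assume $R>0$. Write $\{c\}=2\sinh(c\,\partial_t/2)$ and $\ep_{jk}=(j+\frac12)\ep_1+(k+\frac12)\ep_2$. Then
\[
\frac{e^{R\ep_1\partial_t}}{\{\ep_1\}\{\ep_2-\ep_1\}}+\frac{e^{R\ep_2\partial_t}}{\{\ep_1-\ep_2\}\{\ep_2\}}-\frac1{\{\ep_1\}\{\ep_2\}}=-\sum_{\substack{j,k\ge0\\ j+k\le R-3/2}}e^{\ep_{jk}\partial_t}.
\]
Indeed, both sides vanish at $R=\frac12$, and raising $R$ by one adds the same geometric sum to each. Apply this identity to $-\log(t+v)$, and evaluate the unstable terms by \eqref{eq:sums}. Since $b_1^{(1)}+b_1^{(2)}-b_1=-\frac18$, we obtain
\[
t^{R^2/2-1/8}\,e^{\bb^{(1)}(t;v+R\ep_1)+\bb^{(2)}(t;v+R\ep_2)-\bb(t;v)}=\prod_{j+k\le R-3/2}(t+v+\ep_{jk}).
\]
The right side is a polynomial. Now apply Proposition~\ref{prop:gap} to both factors.
\end{proof}

\section{Proof of the blowup equation}\label{sec:proof}

\subsection{Integrality of the vanishing periods}
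To apply Corollary~\ref{cor:local}, we must express $f_i$ through the periods at infinity. Call a vector $x\in H'$, depending on $u$ and $\gamma$, \emph{flat} if $\Phi x$ is constant.

\begin{lemma}\label{lem:special}
Let $f$ solve \eqref{eq:ode}. Then $\alpha=(\mu f_\infty,f)$ is constant, and so is $(x,f)-\alpha\,\nabla_x\partial_aF_0$ for every flat $x$.
\end{lemma}

After specialization, ``constant'' means independent of $u$ and $\delta$.

\begin{proof}
The first claim holds because $\mu$ is skew and $x'*G$ is symmetric. For the second, eliminate $\partial_{x'}x_0$ by means of $\partial_{x'}(x,f_\infty)=0$. Then \eqref{eq:mu} and \eqref{eq:yuk} give
\begin{align*}
\partial_{x'}(x,f)&=\frac{\big(x*x',\,G[(1,f_\infty)\mu f-(1,f)\mu f_\infty]\big)}{(1,f_\infty)}\\
&=-\alpha\,\frac{(x*x',G1)}{(1,f_\infty)}=\alpha\,\nabla_{x'}\nabla_x\partial_aF_0.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:exc}
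Let $e=e_j$. At $u_e$ we have $f_e=\ii(e-f_\infty)$, $s_e=s_\infty$ and $\exp(t_e)=-Q^e$. Moreover $(1+Q^{-e})/w_j\in1+u^{-1}\cR_0$, and
\[
F_0=P+\sum_j\Li_3(-Q^{e_j})+F_0^+,
\]
where $F_0^+$ involves only classes with $\ell>0$ and $\ell'\ge0$.
\end{lemma}

\begin{proof}
By \eqref{eq:inR}, $f_\infty$ is regular at $u_e$. Pair $\mu f_\infty=-(u-\cE)\partial_uf_\infty$ with $f_e$ and set $u=u_e$. This gives $(\mu f_\infty,f_e)=0$, that is, $s_e=s_\infty$. By Lemma~\ref{lem:special}, $f_e=c f_\infty+\gamma'$ with $c\in\C$ and $\gamma'\in H^2(S,\C)$. Setting $u=u_e$ and $\delta=0$ gives $\gamma'=\ii e$. Since $u_e(1,\sr_e)=(E,\sr_e)=\ii+O(\delta)$, pairing with $1$ gives $c=-\ii$.

It follows that $t_e-\log(-Q^e)$ is constant. It vanishes at $u=u_e$, $\delta=0$. So $1+Q^{-e}=1+c_j\xi e^{a_+}$ vanishes at $u_e$, and division by $w_j$ gives the next claim.

By \eqref{eq:yuk}, $\partial_a^3F_0=\omega^{-3}(1,G1)$. Its polar part at $u_e$ is that of $-1/(\omega\Delta_e)$, hence that of $1/t_e$. The same is true of $\partial_a^3\Li_3(-Q^e)=(1+Q^{-e})^{-1}$. Therefore $\partial_a^3F_0^+\in\cR_0[u]$. The substitution $u\mapsto e^a$ is an automorphism of this ring, and all classes in $F_0^+$ have $E\cdot\beta\ge1$. As the specialization was arbitrary, no class with $\ell'<0$ occurs. A nonzero effective class with $\ell=0$ has $\ell'<0$.
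\end{proof}

Let $P_{S_0}$ be the cubic polynomial of $S_0$, and put
\[
F_0^\flat=P_{S_0}+\sum_j\Li_3(-Q^{-e_j})+F_0^+ .
\]
We have $P-P_{S_0}=\frac16\sum_j\big((\log Q^{e_j})^3-(\log m^{e_j})^3\big)$. Hence the third derivatives of $F_0$ and $F_0^\flat$ which involve $\partial_a$ are the Novikov and flopped expansions of the same elements of $\cR[w^{-1}]$. In particular, Lemma~\ref{lem:special} holds for flopped expansions, with $F_0^\flat$ in place of $F_0$.

Let $U=\C\setminus\{u_i^0\}$. Analytic statements about flopped expansions refer to each coefficient of $\delta$ separately. By \emph{the ray} to $u_i^0$ we mean the radial path from infinity.

\begin{lemma}\label{lem:inner}
The series $f_\infty$, $\omega^{-1}$ and the second derivatives of $F_0^\flat$ converge for large $u$ and continue along all paths in $U$, with $\operatorname{Re}\partial_a^2F_0^\flat>0$ at $\delta=0$. For each inner $i$, the series $f_i$ converges near $u_i^0$. For suitable determinations of $\log u$ and of $\log m$ on $S_0$, and a suitable sign, the vector $\check f_i=\pm2\pi f_i$ satisfies, along the ray,
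\[
(x,\check f_i)=\nabla_x\partial_aF_0^\flat\quad(x\in H'),\qquad(\mu f_\infty,\check f_i)=1 .
\]
\end{lemma}

\begin{proof}
First let $S=S_0$. Its mirror is
\[
W=X_1+X_2+\frac{m}{X_1X_2}\qquad\text{or}\qquad W=X_1+\frac{m_1}{X_1}+X_2+\frac{m_2}{X_2}.
\]
Put $\Omega=d\log X_1\,d\log X_2$. By the mirror theorem~\cite{Giv1}, the $u_i$ are the critical values of $W$, and $\omega=(2\pi\ii)^{-2}\oint\Omega/(u-W)$. Moreover $\pm(1,Y_i)$ is the stationary phase expansion of $(2\pi z)^{-1}\int e^{W/z}\Omega$.

Take $\gamma$ real, and let $u_i$ be the minimum of $W$ on $\mathbb R_{>0}^2$. Let $\mathcal A$ be the $\Omega$-area of $\{W\le u\}\subset\mathbb R_{>0}^2$. Inverting the Laplace transform gives $\mathcal A=\pm2\pi a_i$. By Lemma~\ref{lem:special}, $a_i-\alpha\,\partial_aF_0$ is an affine function of $(a,\gamma)$. The region $\{W\le u\}$ differs by a set of bounded area from the polygon on which every monomial of $W$ is at most $u$. So both $\mathcal A$ and $\partial_aF_0$ are $\frac12(aE-\gamma)^2+O(1)$ as $aE-\gamma$ tends to infinity in any ample direction. Therefore $2\pi\alpha=\pm1$ and $\mathcal A-\partial_aF_0$ is constant. This gives the required identities for real $\gamma$.

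They persist under continuation in $\gamma$ as long as $u_i$ remains a simple eigenvalue of maximal modulus. For $u_i=3e^{\gamma/3}$ this always holds. For $u_i=2e^{\gamma_1/2}+2e^{\gamma_2/2}$ it holds when $|\operatorname{Im}(\gamma_1-\gamma_2)|\le\pi$. With the values of $m$ chosen in \S\ref{ss:spec}, every eigenvalue is reached in this way.

For $u\in U$ the curve $W=u$ has a smooth compactification of genus one. The functions $2\pi\ii\omega$ and $\partial_u\mathcal A$ are periods of its holomorphic form, and their ratio is not constant. So they never vanish and their ratio is never real. Hence the real part of $\partial_a^2F_0=\omega^{-1}\partial_u\mathcal A$ keeps the positive sign it has for large $u$.

Now let $S$ be arbitrary. The matrix $G$ is a power series in $\delta$ whose coefficients are rational and regular on $U$. At $\delta=0$, the series $G$, $f_\infty$ and $f_i$ reduce to those of $S_0$, and then so does $F_0^\flat$ by \eqref{eq:yuk}. The coefficients of $f_\infty$ and $f_i$ successively solve inhomogeneous versions of the Fuchsian system of $S_0$. They therefore converge and continue along all paths. The same follows for the second derivatives of $F_0^\flat$, by \eqref{eq:yuk}. By Lemma~\ref{lem:special}, the two identities need only be checked at $\delta=0$. Only $x=e_j$ is new. There the left side is zero, so the right side is constant, and it tends to zero as $u\to\infty$.
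\end{proof}

\subsection{Regularity of the blowup sum}
From now on we restrict $x$ to scalars $x_0$. Put
\[
\cP_s(x_0,\eta)=\prod_{p=1,2}\cW^{(p)}_{s,k_p}\big(x_0+\ep_p(\rho+\eta)\big).
\]
In each degree this is a polynomial in the scalar $\eta$. Let $\partial_p$ be the scalar derivative of the $p$-th factor. Then $h_1\partial_1^2+h_2\partial_2^2=h(\partial_1+\partial_2)^2-(\ep_1\partial_1+\ep_2\partial_2)^2$. So \eqref{eq:heat} gives
\begin{equation}\label{eq:heatP}
\cP_s=\exp\big(\tfrac s2(h\partial_{x_0}^2-\partial_\eta^2)\big)\cP_0 .
\end{equation}
Define $\eta_n$ by $(\rho+\eta_n,f_\infty)=n$, so that $\Phi(\rho+\eta_n)=\rho+n\sigma$. Put $\sg(n)=\nabla_{\rho+\eta_n}^2F_0^\flat$, a quadratic polynomial in $n$, and put $R_j=\rho\cdot e_j-n$. By \eqref{eq:inR} and Lemma~\ref{lem:exc},
\begin{equation}\label{eq:weight}
\omega^{-1/2}\mathbf\Delta^{-1/8}e^{-\sg(n)/2}\in\C^*\,u^{-\chi_n}\prod_jw_j^{R_j^2/2-1/8}\,(1+u^{-1}\cR_0).
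\end{equation}
Here $\chi_n$ is the Euler characteristic of the image of $L_n$ in $H^2(S_0,\Z)$, and it grows quadratically in $n$. The exponents $R_j^2/2-1/8$ are nonnegative integers. Replacing $F_0^\flat$ by $F_0$ multiplies \eqref{eq:weight} by a factor independent of $u$ and $n$.

Apply Proposition~\ref{prop:graph} to the three partition functions in $\Lambda$, and use \eqref{eq:sums} and Corollary~\ref{cor:F1}. We may divide $\Lambda$ by an invertible factor independent of $u$, since this does not affect \eqref{eq:goal}. We then obtain
\begin{equation}\label{eq:V}
\cW_{s_\infty,0}(x_0)\,\Lambda(a-\omega x_0)
=\omega^{-1/2}\mathbf\Delta^{-1/8}\sum_n(-1)^{n-\frac12}e^{-\sg(n)/2}\,\cP_{s_\infty}(x_0,\eta_n).
\end{equation}

\begin{definition}
Let $\cV(x_0)$ be a series which is polynomial in $x_0$ in each degree. We call it \emph{admissible} if the following conditions hold.
\begin{enumerate}
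\item[(a)] Its coefficients lie in $\cR[w^{-1}]$. Their flopped expansions converge for large $u$ and continue along all paths in $U$.
\item[(b)] For every $i$, the series $e^{-\bb_i(x_0)}\exp\big(\frac h2(s_i-s_\infty)\partial_{x_0}^2\big)\cV$ is regular at $u_i$.
\end{enumerate}
For exceptional $i$, regularity means that the coefficients lie in $\K[[\Delta_i]]$. For inner $i$, it means that their continuations along the ray are holomorphic at $u_i^0$.
\end{definition}

Let $\mathcal O$ be the ring of holomorphic functions on a small disc about $u_i^0$. By Weierstrass division, an element of $\mathcal O(\!(\delta)\!)[\Delta_i^{-1}]$ whose expansion lies in $\K[[\Delta_i]]$ belongs to $\mathcal O(\!(\delta)\!)$. So Proposition~\ref{prop:gap} and Corollary~\ref{cor:local} give regularity in the sense of (b) at inner eigenvalues as well.

\begin{proposition}\label{prop:adm}
The series \eqref{eq:V} is admissible.
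\end{proposition}

\begin{proof}
In a fixed degree, $\cP_{s_\infty}(x_0,\eta_n)$ is a polynomial in $n$ and $x_0$ over $\cR[w^{-1}]$. By \eqref{eq:weight}, the sum converges in that ring. By Lemma~\ref{lem:inner}, its flopped expansion converges locally uniformly on the universal cover of $U$. This proves (a).

At $u_{e_j}$, Lemma~\ref{lem:exc} gives $s_{e_j}=s_\infty$ and $-\ii(\rho+\eta_n,f_{e_j})=R_j$. By \eqref{eq:weight} and Corollary~\ref{cor:local}, each summand satisfies (b).

Let $i$ be inner, and choose logarithms as in Lemma~\ref{lem:inner}. A change of logarithms multiplies \eqref{eq:V} by a constant, because the classes $\beta_n$ are integral. We have $\frac12\sg'(n)=(\rho+\eta_n,\check f_i)$. Viewed as a Gaussian in $\eta=\eta_n$, the function $e^{-\sg(n)/2}$ thus has variance
\[
\frac1{(1,f_\infty)(1,\check f_i)}=\frac{(\mu f_\infty,\check f_i)}{(1,f_\infty)(1,\check f_i)}=s_\infty-s_i .
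\]
For $R\in\Z+\frac12$, let $\check\sg(R)$ be the critical value of $n\mapsto\sg(n)-4\pi\ii Rn$. It is attained at $\eta=\check\eta_R$, where $x_R=\rho+\check\eta_R$ satisfies $(x_R,\check f_i)=2\pi\ii R$. For any polynomial $\varphi$, Poisson summation gives
\begin{multline*}
\omega^{-1/2}\sum_n(-1)^{n-\frac12}e^{-\sg(n)/2}\varphi(\eta_n)\\
=c\,(1,f_i)^{-1/2}\sum_{R\in\Z+\frac12}(-1)^{R-\frac12}e^{-\check\sg(R)/2}\big(e^{\frac12(s_\infty-s_i)\partial_\eta^2}\varphi\big)(\check\eta_R),
\end{multline*}
with $c\in\C^*$. By \eqref{eq:heatP}, the operator $\exp\big(\frac h2(s_i-s_\infty)\partial_{x_0}^2\big)$ therefore sends \eqref{eq:V} to
\begin{equation}\label{eq:dual}
c\,(1,f_i)^{-1/2}\mathbf\Delta^{-1/8}\sum_R(-1)^{R-\frac12}e^{-\check\sg(R)/2}\,\cP_{s_i}(x_0,\check\eta_R).
\end{equation}
The vector $x_R$ is regular at $u_i$, and $-\ii(x_R,f_i)=\pm R$. By \eqref{eq:yuk}, $\partial_u\check\sg(R)=(x_R,Gx_R)$, which has polar part $-R^2/\Delta_i$. So $e^{-\check\sg(R)/2}$ is $\Delta_i^{R^2/2}$ times the exponential of a quadratic polynomial in $R$ with coefficients in $\mathcal O[[\delta]]$. By Corollary~\ref{cor:local}, each summand of \eqref{eq:dual} becomes regular after multiplication by $e^{-\bb_i(x_0)}$. The factor $\Delta_i^{R^2/2-1/8}$ makes each $\delta$-coefficient of the sum converge uniformly near $u_i^0$. This proves (b).
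\end{proof}

\subsection{Proof of Theorem~\ref{thm:I}}
Let $C^{[j]}$ be the part of degree $j$ of $C=\cD^{-1}\Lambda$. We prove by induction on $j$ that $C^{[j]}$ lies in $\cR$ and has no negative powers of $u$.

Write $C'=\sum_{j'<j}C^{[j']}=\sum_{k\ge0}C'_ku^k$. By induction, in each degree the $\delta$-coefficients of $C'$ are polynomials in $u$. By Proposition~\ref{prop:graph},
\begin{equation}\label{eq:WC}
\cW_{s_\infty,0}(x_0)\,(\cD C')(a-\omega x_0)=\sum_kC_k'\,\cW_{s_\infty,k}(x_0).
\end{equation}
For any $s$, the series $\sum_kC_k'\cW_{s,k}$ is obtained from $e^{-yu}\cW_s$ by replacing each $y^l$ with $\partial_u^lC'$. This is a finite sum in each degree. So \eqref{eq:WC} is admissible, by \eqref{eq:heat} and Proposition~\ref{prop:gap}.

Subtract \eqref{eq:WC} from \eqref{eq:V}. By Proposition~\ref{prop:adm}, the difference is admissible. It has no terms of degree less than $j$. Its part of degree $j$ is $C^{[j]}$, which does not depend on $x_0$. The operator $h\partial_{x_0}^2$ preserves degrees, and $\bb_i$ has positive degree. Condition (b) therefore says that $C^{[j]}$ itself is regular at every $u_i$.

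Regularity at the exceptional eigenvalues gives $C^{[j]}\in\cR$. Consider one of its $\delta$-coefficients. It is meromorphic at infinity, continues along all paths in $U$, and is holomorphic at the end of each ray. The loops around the rays generate $\pi_1(U)$. So this coefficient is single-valued and entire, hence a polynomial in $u$. This completes the induction and proves \eqref{eq:goal}. \qed

\section{Finiteness and examples}\label{sec:ex}

\subsection{Proof of Theorem~\ref{thm:II}}
(i) A rational surface with $E^2>0$ deforms to a del Pezzo surface. So all contributing classes $\beta\neq0$ have $E\cdot\beta>0$, and there are finitely many for each value of $E\cdot\beta$. Hence $Z_k/Z_0=e^{ka}(1+O(e^{-a}))$, and \eqref{eq:Lambda} gives $\Lambda=O(e^{k_{\max}a})$. Comparing powers of $e^a$ in Theorem~\ref{thm:I} gives a triangular system for the $C_k$. This proves their vanishing for $k>k_{\max}$, and the last assertion.

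We have $\chi(L_n)=1+\frac12(\rho-nE)^2-\frac18E^2$. By the Hodge index theorem its minimum is at most $1$, with equality exactly when $\rho\in\Z E$. This gives the stated values of $k_{\max}$. If $k_{\max}\ge0$, then
\begin{equation}\label{eq:top}
C_{k_{\max}}=m^{E/12-\rho/2}\sum_{n:\ \chi(L_n)\text{ minimal}}(-1)^{n-\frac12}m^{\beta_n}e^{\vartheta_n}.
\end{equation}
The sum has one term or two consecutive terms, and $\beta_{n+1}-\beta_n=-L_n$. So it can vanish only if $\rho\in\Z E$. In that case we may reindex so that $\rho=0$. The sum is then $2\sinh\frac12(k_1\ep_1+k_2\ep_2)$, which is nonzero because $k_1+k_2\ge1$.

(ii) If $E^2\ge0$, then $S$ deforms to a surface on which $E$ is nef. So $\cD^{-1}$ does not raise the order in $u$. Since $\chi(NK_S)\ge1$ for all $N$, the series $C$ for $\cB^0_{0,0}$ has only negative powers of $u$. By \eqref{eq:goal}, it is zero.

Suppose $E^2<0$, and put $\mathbf q=e^{-\partial_a^2F_0}=Q^E(1+\cdots)$. The part of degree one of $\cB^0_{0,0}/Z_0$ is an invertible multiple of
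\[
\sum_n(-1)^{n-\frac12}\mathbf q^{n^2/2}\Big(\frac{\kappa n^3}6\,\partial_a^3F_0+n\sum_p\ep_p\partial_aF_1^{(p)}\Big).
\]
By Jacobi's identity, its vanishing would give
\[
\kappa E_2(\mathbf q)=-24\,(\partial_a^3F_0)^{-1}\sum_p\ep_p\partial_aF_1^{(p)},
\]
where $E_2=1-24\mathbf q-\cdots$ is the Eisenstein series. The right side involves only classes with $E\cdot\beta\ge0$. The left side contains $Q^E$, which is a contradiction. \qed

\subsection{Examples}\label{ss:ex}
\emph{The NS limit.} Let $S$ be a weak del Pezzo surface with a smooth anticanonical curve. At $\kappa=0$ the refined free energy is the ordinary local one. Its residue at $\ep_1=0$ is the maximal-contact relative free energy, by~\cite[Theorem~A2]{BS} and deformation of the pair. Let $\ep_1\to0$ in $\cB^0_{0,0}/Z_0=0$, as in~\cite[Appendix~B]{FGZ}. The result is the NS vanishing blowup equation of~\cite[Theorem~II]{FGZ}.

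\emph{One Wilson loop.} If $E^2>0$, a single insertion turns the vanishing equation into a unity equation. By \eqref{eq:top},
\[
\cB^0_{1,0}=2\sinh(\ep_1/2)\,m^{E/12}Z_0 .
\]

\emph{Large fluxes.} Let $E^2>0$ and $\rho\cdot E=0$. Then $k_{\max}=k_1+k_2-1-\rho^2/2$. On $\mathbb P^1\times\mathbb P^1$, the flux of bidegree $(l,-l)$ gives $\cB^\rho_{0,0}=\sum_{k=0}^{l^2-1}C_kZ_k$. On a del Pezzo surface of degree one, the fluxes modulo $E$ form the $E_8$ lattice. Without insertions, the origin gives the vanishing equation and the $240$ roots give the unity equations. Every vector with $\rho^2=-2l$, $l\ge2$, gives an equation whose highest term is $Z_{l-1}$.

\end{document}
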